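# Open orbits and the Aubry–André formula for Bloch electrons in a magnetic field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a two-dimensional periodic Hamiltonian in a constant magnetic field and find the limit of its spectrum, in Lebesgue measure, as the flux tends to a rational number. Away from band crossings, the limit is the set of energies at which the Fermi curve has a non-contractible component. On compact sets of such energies there is absolutely continuous spectrum, and the total length of the gaps is smaller than any power of the flux increment. No arithmetic condition, analyticity or symmetry is assumed.

The result covers tight-binding models with any number of bands, Schrödinger operators in the plane in weak and strong fields, and smooth one-frequency Schrödinger operators at every coupling. For the last class it shows, in particular, that the measure of the spectrum tends to $|\max V-\min V-4|$ as the frequency tends to zero.

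## 1. Introduction

This paper extends the Aubry–André formula, in asymptotic form, from the Almost Mathieu operator to a general crystal in a magnetic field.

### 1.1. History and background

Let $V$ be a real function on $\mathbb T=\mathbb R/\mathbb Z$, and put
$$
(H_{\alpha,\theta}\psi)(x)=\psi(x+1)+\psi(x-1)+V(\theta+x\alpha)\psi(x),\qquad \Sigma_\alpha=\bigcup_\theta\sigma(H_{\alpha,\theta}).\tag{1.1}
$$
The choice $V=2\lambda\cos2\pi\theta$, $\lambda>0$, gives the Almost Mathieu operator. It describes an electron with dispersion law $2\cos2\pi\kappa+2\lambda\cos2\pi\theta$ in a magnetic field of flux $\alpha$. The Aubry–André formula, conjectured in [AA] and proved in [AvMS, L, JK, AK], says that $|\Sigma_\alpha|=|4-4\lambda|$ for irrational $\alpha$.

Classically, the quasimomentum moves along a level curve of the dispersion law. Such an orbit is *open* if it winds around the torus. For the law above this happens when $|E|<|2-2\lambda|$, so the measure of the spectrum equals the length of the window of open orbits. This reading of the formula is physics folklore (cf. [T1]). The proofs, however, rest on identities special to the cosine.

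### 1.2. The spectrum near a rational frequency

The closest known results are the following.

1. At irrational $\alpha$ and for analytic $V$, the set $\Sigma_\alpha$ is an almost everywhere limit of spectra at suitable rational approximants [JM].
2. Gorodetski and Kleptsyn [GK] proved that Lebesgue measure on the intersection spectrum $\bigcap_\theta\sigma(H_{\alpha,\theta})$ of the Almost Mathieu operator is continuous in $\alpha$, and smooth against analytic test functions. For $\lambda>1$ they define the relevant set by duality. They ask for a dynamical explanation of that set, and for an extension to other potentials [GK, Section 6.1].
3. Jitomirskaya, Li and Shao [JLS] proved continuity in measure, for all analytic $V$, of the set equal to the intersection spectrum at rational $\alpha$ and to the absolutely continuous spectrum at irrational $\alpha$. This leaves out the energies with positive Lyapunov exponent.

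Our first result describes the whole spectrum. Let $[E_j^-(\theta),E_j^+(\theta)]$, $1\le j\le q$, be the bands of $H_{p/q,\theta}$. Let $J_j$ be the interval with endpoints
$$
\max_\theta E_j^-(\theta)\quad\text{and}\quad\min_\theta E_j^+(\theta),
$$
*in whichever order they come*, and put $\Sigma^*_{p/q}=\bigcup_jJ_j$. Let $\mathcal X_{p/q}$ be the set of energies at which two bands touch for some $\theta$.

**Theorem 1.1.** *For every $V\in C^\infty(\mathbb T)$ and every $p/q$,*
$$
\big|(\Sigma_\alpha\,\triangle\,\Sigma^*_{p/q})\setminus\mathcal X_{p/q}\big|\to0\qquad\text{as }\alpha\to p/q,\ \alpha\ne p/q .
$$

For analytic $V$ the set $\mathcal X_{p/q}$ is finite, unless some gap is closed for all phases [JLS, Lemma 2.2]. For $q=1$ it is empty, which gives the following.

**Corollary 1.2.** *For every $V\in C^\infty(\mathbb T)$, $\ \lim_{\alpha\to0}|\Sigma_\alpha|=|\max V-\min V-4|$.*

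**Example 1.3.** The Almost Mathieu discriminant is $Q_\lambda(E)-2\lambda^q\cos2\pi q\theta$, so $\Sigma^*_{p/q}=\{|Q_\lambda|\le|2-2\lambda^q|\}$. This is the set used in [GK], in both regimes. It consists of the energies of open orbits, which wind in the phase direction for $\lambda<1$ and in the momentum direction for $\lambda>1$. This is the explanation requested there.

### 1.3. Open and closed orbits

A *symbol* is a $C^\infty$ map $a(k)=\sum_{m\in\mathbb Z^2}\hat a(m)e^{2\pi im\cdot k}$ from $\mathbb T^2$ to the self-adjoint trace class operators on a separable Hilbert space $\mathfrak h$. Write $n\wedge m=n_1m_2-n_2m_1$. The magnetic Hamiltonian with flux $\alpha$ acts on $\ell^2(\mathbb Z^2;\mathfrak h)$ by
$$
H_\alpha(a)=\sum_m\hat a(m)\otimes W_m,\qquad (W_m\varphi)(n)=e^{i\pi\alpha\,n\wedge m}\varphi(n+m).\tag{1.2}
$$
Let $\Sigma_\alpha$ be its spectrum, $\nu_\alpha(f)=\operatorname{Tr}f(H_\alpha)(0,0)$ its density of states, and $\nu'_\alpha$ the density of the absolutely continuous part of $\nu_\alpha$. If $\dim\mathfrak h=\infty$, we consider only positive energies.

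The *Fermi set* is $F_E=\{k:E\in\sigma(a(k))\}$. On its complement, the number $n(E,k)$ of eigenvalues of $a(k)$ above $E$ is locally constant.

**Definition.** An energy $E$ is *open* if $\mathbb T^2\setminus F_E$ contains two smooth non-contractible simple closed curves on which $n(E,\cdot)$ takes different values. It is *closed* if the lift of $F_E$ to $\mathbb R^2$ is the disjoint union of the integer translates of a compact, possibly empty, set.

The sets $\mathcal O$ and $\mathcal C$ of open and closed energies are open subsets of the line. Let $\mathcal X$ be the set of energies that are a multiple eigenvalue of some $a(k)$. The following is our main result.

**Theorem 1.4.** *Let $a^{(\alpha)}$, $\alpha\neq0$, be symbols that are bounded in $C^\infty$ and converge to $a$ as $\alpha\to0$. Let $\Sigma_\alpha,\nu_\alpha$ refer to $H_\alpha(a^{(\alpha)})$, and $\mathcal O,\mathcal C,\mathcal X$ to $a$.*

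1. *For every compact $I\subset\mathcal O$ there is $c>0$ such that $|\{E\in I:\nu'_\alpha(E)<c\}|=O(|\alpha|^\infty)$. In particular, $|I\setminus\Sigma_\alpha|=O(|\alpha|^\infty)$.*
2. *For every compact $I\subset\mathcal C$, $\ |I\cap\Sigma_\alpha|=O(|\alpha|^\infty)$.*
3. *Almost every $E\notin\mathcal X$ is open or closed, according to whether or not $F_E$ has a non-contractible component. Hence $|(\Sigma_\alpha\triangle\mathcal O)\cap(I\setminus\mathcal X)|\to0$ for every compact $I$.*

Since $\nu_\alpha$ is a sum of spectral measures, part (1) gives absolutely continuous spectrum for the two-dimensional operator. For one band, the theorem takes a simple form.

**Corollary 1.5.** *For $a\in C^\infty(\mathbb T^2,\mathbb R)$ put*
$$
c_-(a)=\inf_\gamma\max_\gamma a,\qquad c_+(a)=\sup_\gamma\min_\gamma a,
$$
*where $\gamma$ runs over smooth non-contractible simple closed curves. Then $|\Sigma_\alpha\,\triangle\,(c_-,c_+)|\to0$ as $\alpha\to0$.*

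**Remark 1.6.** The set $\mathcal X$ cannot be dropped from (3). For $a=\operatorname{diag}(2\cos2\pi k_1,2\cos2\pi k_2)$ no energy is open, while $\Sigma_\alpha=[-2,2]$.

Part (2) is essentially due to Helffer and Sjöstrand [HS1, HS2]; the new statement is (1). Semiclassical descriptions of open orbits were given in [BDP, P]. Dinaburg, Sinai and Soshnikov [DSS] obtained spectrum of positive measure for nearly one-dimensional potentials and Diophantine flux. Fedotov and Klopp [FK] found absolutely continuous spectrum for adiabatic operators on the line whose orbits extend in the position direction.

### 1.4. Schrödinger operators in the plane

Let $V$ and $\mathbf A_0$ be smooth and periodic with respect to a lattice with cell $\Omega$, and let
$$
\mathcal L_B=\big(-i\nabla-\mathbf A_0-\tfrac B2(-x_2,x_1)\big)^2+V\quad\text{on }L^2(\mathbb R^2).
$$
Fix $B_0$ with $B_0|\Omega|\in2\pi\mathbb Z$. This includes $B_0=0$, and any rational flux after passing to a sublattice. Define $\mathcal O,\mathcal C,\mathcal X$ from the Bloch eigenvalues of $\mathcal L_{B_0}$, now counting those below $E$.

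**Theorem 1.7.** *As $B\to B_0$, the conclusions of Theorem 1.4 hold for the spectrum and the density of states of $\mathcal L_B$, with $B-B_0$ in place of $\alpha$.*

In a strong field the potential itself plays the role of the dispersion law.

**Theorem 1.8.** *Let $\mathbf A_0=0$ and $V\in C^\infty(\mathbb T^2)$, and fix an integer $n\ge0$. As $B\to\infty$, the Landau cluster $\sigma(\mathcal L_B-(2n+1)B)\cap(-B,B)$ converges in measure to $(c_-(V),c_+(V))$. So does the essential support of its absolutely continuous part.*

### 1.5. Main ideas and scheme of the proof

An open orbit gives quasimodes with error $O(|\alpha|^\infty)$. This says nothing about the measure of the spectrum, which may have gaps at all smaller scales. We have to control these scales for a fixed, arbitrary $\alpha$.

A canonical transformation turns the two curves in the definition of an open energy into circles of constant phase (Section 5). In the one-dimensional fibers of $H_\alpha$ these circles become *barriers*: places where every approximate eigenfunction is small (Section 2). The different values of $n(E,\cdot)$ force a spectral flow between two barriers, as in Thouless' pump [T2]. This produces a localized quasimode (Section 3).

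In Section 4 we reproduce both the barriers and the quasimode at larger and larger scales. If the rotation by $\alpha$ is well distributed at the next scale, we use a multiscale step in the spirit of [FS]. Otherwise $\alpha$ is very close to a fraction with small denominator. Then the old barriers make the bands at that fraction thin, most energies turn out to be open *for that fraction*, and Section 3 applies again. This restart replaces a Diophantine condition. Cutting eigenfunctions where they are small, and then counting bands, is an idea from [AvMS, JK].

The proofs are assembled in Section 6.

## 2. Barriers

In Sections 2–4, $a$ is a single symbol from a fixed bounded subset of $C^\infty$, and $E$ belongs to a compact interval $I\subset(0,\infty)$. If $\dim\mathfrak h<\infty$, positivity is arranged by adding a constant to $a$. We fix an integer $b\ge41$ and put $A=10b^2$. Constants $C,C_s$, and the meaning of "large", depend only on the bounded set, $I$, $b$ and the arbitrary exponent $s$.

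### 2.1. One-dimensional fibers

Write $k=(\kappa,\theta)$ and $a=\sum_na_n(\theta)e^{2\pi in\kappa}$. For a *profile* $\vartheta:\frac12\mathbb Z\to\mathbb R$, define a self-adjoint operator on $\ell^2(\mathbb Z;\mathfrak h)$ by
$$
H[\vartheta](x,y)=a_{y-x}\big(\vartheta(\tfrac{x+y}2)\big).
$$
Let $H_{\alpha,\theta}$ correspond to $\vartheta(t)=\theta+\alpha t$. The gauge change $e^{-i\pi\alpha n_1n_2}$ and the Fourier transform in $n_2$ turn (1.2) into $\int^\oplus_{\mathbb T}H_{\alpha,\theta}\,d\theta$. Thus
$$
\Sigma_\alpha=\bigcup_\theta\sigma(H_{\alpha,\theta}),\qquad \nu_\alpha(f)=\int_{\mathbb T}\operatorname{Tr}f(H_{\alpha,\theta})(0,0)\,d\theta .
$$
Translation by one site replaces $\theta$ with $\theta+\alpha$. Also, $\|H_{\alpha,\theta}-H_{\alpha,\theta'}\|\le C_0|\theta-\theta'|$, where $C_0\ge1$ does not depend on $b$. The moments of $E^2\,d\nu_\alpha$ are continuous in $\alpha$ by (1.2), so $\nu_\alpha$ is vaguely continuous in $\alpha$ on $(0,\infty)$.

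Put $\Lambda_R=[-R,R]\cap\mathbb Z$ and $\|\psi\|_\Lambda=\|1_\Lambda\psi\|$. The $C^1$ norms of the $a_n$ decay faster than any power. Summing over diagonals, we get for all profiles
$$
\|1_\Lambda H[\vartheta]1_{\Lambda'}\|\le C_s\operatorname{dist}(\Lambda,\Lambda')^{-s},\tag{2.1}
$$
$$
\|(H[\vartheta]-H[\vartheta'])1_\Lambda\|\le C\varepsilon\quad\text{if }\ |\vartheta(t)-\vartheta'(t)|\le\varepsilon(1+\operatorname{dist}(t,\Lambda))\ \text{ for all }t.\tag{2.2}
$$

When counting eigenvalues and bands, we count only those reaching above $\frac12\min I$. The restriction of $H[\vartheta]$ to $L$ sites has trace norm at most $CL$, and hence at most $CL$ eigenvalues.

For a reduced fraction $p/q$, let $\lambda_1(\kappa,\theta)\ge\lambda_2(\kappa,\theta)\ge\dots$ be the positive eigenvalues, padded by zeros, of $H_{p/q,\theta}$ on sequences with $\psi(x+q)=e^{2\pi i\kappa}\psi(x)$. There are at most $Cq$ bands. Each $\lambda_j$ is continuous, and is $C_0$-Lipschitz and $1/q$-periodic in $\theta$. Finally,
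$$
\nu_{p/q}(f)=\frac1q\sum_j\iint f(\lambda_j)\,d\kappa\,d\theta\qquad\text{for $f$ supported in }(0,\infty).\tag{2.3}
$$

### 2.2. Cutting at a barrier

**Definition.** A site $x$ is an *$N$-barrier* for $H=H[\vartheta]$ at energy $E$ if
$$
\|\psi\|_{x+\Lambda_N}\le N^4\|(H-E)\psi\|_{x+\Lambda_{2N}}+N^{-A}\|\psi\|\qquad\text{for all }\psi\in\ell^2 .
$$
An interval $\Lambda$ is *$\rho$-regular* if $\|(H-E)\varphi\|\ge\rho\|\varphi\|$ for all $\varphi$ supported in $\Lambda$.

For an interval or half-line $J$, let $\partial_RJ$ be the $R$-neighborhood of its finite endpoints.

**Lemma 2.1.** *If these endpoints are $N$-barriers and $4N\le R\le\infty$, then*
$$
\|[H,1_J]\psi\|\le CN^4\|(H-E)\psi\|_{\partial_{2N}J}+CN^{-A}\|\psi\|_{\partial_RJ}+C_sN^4R^{-s}\|\psi\| .
$$

*Proof.* We have $[H,1_J]=1_{J^c}H1_J-1_JH1_{J^c}$. Split $\psi$ into its parts on $\partial_NJ$, on $\partial_RJ\setminus\partial_NJ$, and elsewhere. By (2.1) they contribute at most $C\|\psi\|_{\partial_NJ}$, $CN^{-A}\|\psi\|_{\partial_RJ}$ and $C_sR^{-s}\|\psi\|$. To bound the first term, apply the barrier inequality at each endpoint $x$ to $1_{x+\Lambda_R}\psi$, and use (2.1) again. $\square$

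Unless $R$ is specified, we use the lemma with $R=\infty$.

### 2.3. Creating a barrier

**Lemma 2.2.** *Let $N$ be large and let $x+\Lambda_{2N}$ be $\rho$-regular. Then $x$ is an $N$-barrier in each of the following cases:*

*(a) $\rho\ge N^{-1/2}$;*

*(b) $\rho\ge\frac12N^{-3}$, and every interval of length $N^{1/2}$ contains an $n$-barrier, where $n^8\le N\le n^{A/5}$.*

*Proof.* Take $x=0$. Put $r=2A+2$ and $R_j=2N-jN/r$, and let
$$
u_j=\|\psi\|_{\Lambda_{R_j}},\qquad f=\|(H-E)\psi\|_{\Lambda_{2N}}.
$$
Suppose that $0\le\chi\le1$ equals $1$ on $\Lambda_{R_{j+1}}$ and is supported in $\Lambda_{R_j-N/(3r)}$. Regularity gives
$$
u_{j+1}\le\rho^{-1}\big(f+\|[H,\chi]\psi\|\big).
$$

In case (a), take $\chi$ with Lipschitz constant $C/N$. Then $\|[H,\chi]\psi\|\le CN^{-1}u_j+C_sN^{-s}\|\psi\|$.

In case (b), take $\chi=1_J$, where the endpoints of $J$ are $n$-barriers in the middle thirds of the two components of $\Lambda_{R_j}\setminus\Lambda_{R_{j+1}}$. Lemma 2.1 with $R=N/(3r)$ gives $\|[H,\chi]\psi\|\le Cn^4f+Cn^{-A}u_j+C_sN^{-s}\|\psi\|$.

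In both cases,
$$
u_{j+1}\le CN^{7/2}f+CN^{-1/2}u_j+N^{-2A}\|\psi\| .
$$
After $r$ steps we obtain $\|\psi\|_{\Lambda_N}\le CN^{7/2}f+CN^{-A-1}\|\psi\|$. $\square$

## 3. Near a rational frequency: spectral flow

The following property will be carried through the induction.

**Definition.** Given $\alpha$, an energy $E\in I$ is *$N$-good* if:

- **(G1)** for every $\theta$, every interval of length $N^b$ contains an $N$-barrier for $H_{\alpha,\theta}$;
- **(G2)** there are a phase $\theta$ and a unit vector $\varphi$, supported in an interval of length at most $N^b$, with $\|(H_{\alpha,\theta}-E)\varphi\|\le N^{-A/2}$.

By translation, we may always assume that $\varphi$ is supported in $\Lambda_{N^b}$.

**Proposition 3.1.** *Let $\alpha=p/q+\delta$, where $\delta\ne0$ and $N=|\delta|^{-1/2}$ is large. Suppose that*
$$
\operatorname{dist}\big(E,\sigma(H_{p/q,\theta_i})\big)\ge2|\delta|^{1/4},\qquad i=0,1,
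$$
*and that these two operators have different numbers $n_0\neq n_1$ of bands above $E$. Then $E$ is $N$-good.*

*Proof.* Let $\delta>0$; for $\delta<0$, exchange left and right. Choose real representatives $\theta_0<\theta_1<\theta_0+1$, and put $w=N^{-3/4}$.

Consider any profile $pt/q+h(t)$ in which $h$ is $\delta$-Lipschitz. By (2.2), every interval, finite or not, on which $|h-\theta_i|\le w$ is $N^{-1/2}$-regular. By Lemma 2.2(a), every site $x$ at which $h(x)$ is within $\delta$ of $\theta_i+\mathbb Z$ is an $N$-barrier. Taking $h(t)=\theta+\delta t$ proves (G1).

For (G2), let $h_u(t)$ be the point of $[\theta_0-w,\theta_1+w]$ nearest to $u+\delta t$, and put $K_u=H[pt/q+h_u(t)]$. Then
$$
K_{u+q\delta}(x,y)=K_u(x+q,y+q).\tag{3.1}
$$
We claim that $E\in\sigma(K_u)$ for some $u\in[0,q\delta]$.

Suppose not, and let $P_u=1_{(E,\infty)}(K_u)$. The profiles $h_u$ agree outside a bounded set, so $K_u-K_0$ is continuous in trace norm. By the Riesz formula, so is $P_u-P_0$. A trace class difference of two orthogonal projections has integer trace [ASS]. Hence $\operatorname{Tr}(P_{q\delta}-P_0)=0$.

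On the other hand, put $d(x)=\operatorname{Tr}P_0(x,x)$. By (3.1),
$$
\operatorname{Tr}(P_{q\delta}-P_0)=\sum_x\big(d(x+q)-d(x)\big)=\lim_{l\to\infty}\sum_{x=0}^{q-1}\big(d(x+lq)-d(x-lq)\big).
$$
The translates of $K_0$ by $\pm lq$ converge strongly to $H_{p/q,\theta_1+w}$ and $H_{p/q,\theta_0-w}$, and each row converges in trace norm. For all these operators $K$ we have $1_{(E,\infty)}(K)=Kg(K)$ with one continuous function $g$. So the traces of the diagonal entries converge. For a periodic operator, their sum over a period is the number of bands above $E$. The limit is therefore $n_1-n_0\ne0$, a contradiction.

Now take such a $u$ and a unit vector $\psi$ with $\|(K_u-E)\psi\|\le N^{-2A}$. Choose sites $x_0<x_1$ with $|u+\delta x_i-\theta_i|\le\delta$. They are barriers for $K_u$. Cut $\psi$ into its part on $J=[x_0,x_1]$ and its parts on the two remaining half-lines. By Lemma 2.1, $K_u-E$ maps each part to a vector of norm at most $CN^{-A}$.

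The half-lines are $N^{-1/2}$-regular, so $\|1_J\psi\|\ge\frac12$. The profiles of $K_u$ and $H_{\alpha,u}$ agree within distance $N$ of $J$, whence $\|(K_u-H_{\alpha,u})1_J\|\le C_sN^{-s}$. Since $|J|\le2N^2$, this proves (G2). $\square$

## 4. Induction on scales

Put $c=1/(8C_0)$.

**Proposition 4.1.** *Let $\alpha\in\mathbb R$, let $N$ be large, and let $\mathcal G\subset I$ be a Borel set of $N$-good energies. There are a Borel set $\mathcal G'\subset\mathcal G$ with $|\mathcal G\setminus\mathcal G'|\le N^{-b}$ and a measure $\mu\ge c\operatorname{Leb}|_{\mathcal G'}$ such that one of the following holds.*

*(i) $\mu=\nu_\alpha$.*

*(ii) All energies of $\mathcal G'$ are $N'$-good for one $N'\ge N^2$. Moreover, $\mu$ is either $\nu_\beta$ with $|\beta-\alpha|\le1/N$, or the convolution of $\nu_\alpha$ with a probability measure on $[-1/N,1/N]$.*

Put $M=N^{2b}$ and $Q=M^{b-1}$, so that the error in (G2) is $\eta=N^{-A/2}=M^{-5b/2}$. By Dirichlet's theorem there is a reduced fraction $p/q$ with
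$$
q\le Q,\qquad |\alpha-p/q|\le1/(qQ).
$$
We distinguish two cases, according to the size of $q$. In each we remove from $\mathcal G$ a set of measure at most $CM^{-2}\le N^{-b}$.

### 4.1. Large denominator

*Proof of Proposition 4.1 for $q\ge M^4$.* Here $\|\cdot\|_{\mathbb T}$ denotes the distance to $\mathbb Z$. For every $\theta$, any $q$ consecutive integers contain an $x$ with $\|\theta+x\alpha\|_{\mathbb T}\le2/q\le2M^{-4}$.

*Barriers.* Remove the energies within $M^{-3}$ of the spectrum of the restriction of $H_{\alpha,0}$ to $\Lambda_{3M}$. Their measure is at most $CM^{-2}$. For the remaining $E$,
$$
\big\|\big(H_{\alpha,\theta}|_{x+\Lambda_{3M}}-E\big)^{-1}\big\|\le2M^3\quad\text{whenever}\quad\|\theta+x\alpha\|_{\mathbb T}\le3M^{-4}.\tag{4.1}
$$
By (G1) and Lemma 2.2(b), every such $x$ is an $M$-barrier. As $q\le M^{b-1}$, (G1) holds at scale $M$.

*Quasimode.* Cover $\mathbb T$ by at most $2M^4$ closed arcs $T_i$ of length $M^{-4}$. Choose sites $x_i^-\in[-3Q,-Q]$ and $x_i^+\in[Q,3Q]$ that satisfy the condition in (4.1) for all $\theta\in T_i$. Put
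$$
D_i=[x_i^--3M,\;x_i^++3M],\qquad S=\bigcup_i\bigcup_{\theta\in T_i}\sigma\big(H_{\alpha,\theta}|_{D_i}\big).
$$
Eigenvalues are continuous in $\theta$, so near $I$ the set $S$ is a union of at most $CM^4Q$ intervals. By (G2), every $E\in\mathcal G$ is within $\eta$ of $S$. Thus $|\mathcal G\setminus S|\le CM^4Q\eta\le M^{-2}$. Remove this set too, and call what is left $\mathcal G'$.

Let $E\in\mathcal G'$. Take a unit eigenvector $\psi$ of $H_{\alpha,\theta}|_{D_i}$ with eigenvalue $E$, where $\theta\in T_i$, and extend it by zero. Then $(H_{\alpha,\theta}-E)\psi$ vanishes on $D_i$. Let $J=[x_i^-,x_i^+]$, and let $J_\pm$ be the complementary half-lines. By Lemma 2.1, the commutators of $H_{\alpha,\theta}$ with $1_J$ and $1_{J_\pm}$ map $\psi$ to vectors of norm at most $CM^{-A}$.

The vector $1_{J_\pm}\psi$ is supported in $x_i^\pm+\Lambda_{3M}\subset D_i$, so (4.1) gives $\|1_{J_\pm}\psi\|\le CM^{3-A}$. Consequently,
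$$
\|1_J\psi\|\ge\tfrac12,\qquad \|(H_{\alpha,\theta}-E)1_J\psi\|\le CM^{-A}.
$$
Since $|J|\le M^b$, (G2) holds at scale $M$. We take $N'=M$.

*Density of states.* Let $E\in\mathcal G$, and let $\theta_*,\varphi$ be given by (G2) at scale $N$, with $\varphi$ supported in $\Lambda=\Lambda_{N^b}$. Put $U=[E-4C_0\eta,E+4C_0\eta]$ and $\Pi_\theta=1_U(H_{\alpha,\theta})$. For $|\theta-\theta_*|\le\eta$ we have $\|(H_{\alpha,\theta}-E)\varphi\|\le2C_0\eta$. Hence
$$
\tfrac34\le\|\Pi_\theta\varphi\|^2\le\sum_{x\in\Lambda}\operatorname{Tr}\Pi_\theta(x,x)=\sum_{x\in\Lambda}\operatorname{Tr}\Pi_{\theta+x\alpha}(0,0).
$$
The arcs $[\theta_*-\eta,\theta_*+\eta]+x\alpha$, $x\in\Lambda$, are disjoint, because $\|x\alpha\|_{\mathbb T}\ge1/(2Q)$ for $1\le x\le2N^b$. Integrating in $\theta$ gives $\nu_\alpha(U)\ge\eta$. So we can take for $\mu$ the convolution of $\nu_\alpha$ with the uniform distribution on $[-4C_0\eta,4C_0\eta]$. $\square$

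### 4.2. Small denominator

Now let $q<M^4$ and $\delta=\alpha-p/q$, so that $|\delta|\le M^{1-b}$. We first show that the periodic spectrum at any fixed phase is thin in $\mathcal G$.

**Lemma 4.2.** *For every $\theta$, $\ |\mathcal G\cap\sigma(H_{p/q,\theta})|\le CM^{12-b}$.*

*Proof.* Let $E$ belong to this set, and let $\psi$ be a Bloch solution of $H_{p/q,\theta}\psi=E\psi$ with $\max_x\|\psi(x)\|=1$. Put $L=2M^4$ and $\tilde\psi=1_{\Lambda_{3L}}\psi$. Then $\|\tilde\psi\|\le CM^2$. The decay of the $a_n$ and (2.2) give
$$
\|(H_{\alpha,\theta}-E)\tilde\psi\|_{\Lambda_{2L}}\le C_sL^{-s}+C|\delta|L^{3/2}\le CM^{7-b}.
$$
By (G1), $H_{\alpha,\theta}$ has $N$-barriers $x^-\in[-L,0)$ and $x^+\in[q,L]$. The interval $J=[x^-,x^+]$ contains a full period, so $\|1_J\psi\|\ge1$. By Lemma 2.1,
$$
\|(H_{\alpha,\theta}-E)1_J\psi\|\le CN^4M^{7-b}+CN^{-A}M^2\le M^{8-b}.
$$
Thus $E$ is within $M^{8-b}$ of one of the at most $CM^4$ eigenvalues of $H_{\alpha,\theta}|_{\Lambda_L}$. $\square$

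*Proof of Proposition 4.1 for $q<M^4$.* For each of the at most $Cq$ bands, choose phases $\theta_j^-$ and $\theta_j^+$ at which $\lambda_j$ attains its minimum and its maximum over $\mathbb T^2$. Remove three sets from $\mathcal G$.

- The energies outside $\Sigma_{p/q}$. By (G2) and (2.2), all of $\mathcal G$ lies within $M^{2-b}$ of $\Sigma_{p/q}$. So these have measure at most $CM^{6-b}$.
- The energies in the spectra of the operators $H_{p/q,\theta_j^\pm}$. By Lemma 4.2 they have measure at most $CM^{16-b}$.
- The other energies within $2|\delta|^{1/4}$ of those spectra. They have measure at most $Cq^2|\delta|^{1/4}\le CM^{-2}$.

Let $\mathcal G'$ be what is left. Each $E\in\mathcal G'$ lies in the range of some $\lambda_j$, but is not a value of $\lambda_j(\cdot,\theta_j^\pm)$. Therefore
$$
\lambda_j(\kappa,\theta_j^-)<E<\lambda_j(\kappa,\theta_j^+)\qquad\text{for all }\kappa.\tag{4.2}
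$$
For every $\kappa$, the $1/q$-periodic, $C_0$-Lipschitz function $\lambda_j(\kappa,\cdot)$ thus takes the value $E$ at least $q$ times on $\mathbb T$. The area formula and (2.3) give $\nu_{p/q}\ge C_0^{-1}\operatorname{Leb}|_{\mathcal G'}$. Put $\mu=\nu_{p/q}$.

If $\delta=0$, we have (i). If $\delta\ne0$, note that by (4.2) there are fewer than $j$ bands above $E$ at the phase $\theta_j^-$, and at least $j$ at the phase $\theta_j^+$. Proposition 3.1 gives (ii) with $N'=|\delta|^{-1/2}$. $\square$

### 4.3. Passing to the limit

**Corollary 4.3.** *If $N$ is large and every $E\in I$ is $N$-good, then $|\{E\in I:\nu'_\alpha(E)<c\}|\le2N^{-b}$.*

*Proof.* Iterate Proposition 4.1, starting from $\mathcal G=I$. Each scale is at least the square of the previous one, so the set $\mathcal G_\infty$ of energies that are never removed satisfies $|I\setminus\mathcal G_\infty|\le2N^{-b}$. Either the process stops in case (i), or it yields measures that dominate $c\operatorname{Leb}|_{\mathcal G_\infty}$ and converge vaguely to $\nu_\alpha$ on $(0,\infty)$. In both cases $\nu_\alpha\ge c\operatorname{Leb}|_{\mathcal G_\infty}$. $\square$

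## 5. Two semiclassical lemmas

We return to a family $a^{(\alpha)}\to a$ as in Theorem 1.4.

### 5.1. Straightening an open orbit

The following is a form of Egorov's theorem.

**Lemma 5.1.** *Let $\Phi$ be a symplectic diffeomorphism of $\mathbb T^2$. There are symbols $\tilde a^{(\alpha)}$, bounded in $C^\infty$ and converging to $a\circ\Phi$, such that $H_\alpha(\tilde a^{(\alpha)})$ and $H_\alpha(a^{(\alpha)})$ have the same spectrum and the same density of states.*

*Proof.* Every such $\Phi$ is a composition of an element of $\mathrm{SL}(2,\mathbb Z)$, a translation and a Hamiltonian diffeomorphism (see [MS]). The first two are implemented exactly, by a linear change of $n\in\mathbb Z^2$ and by multiplication by a character.

For the third, let $g_t$ be a smooth real time-dependent function on $\mathbb T^2$. Define unitaries by $U_0=1$ and $U_t'=-\frac i{2\pi\alpha}U_tH_\alpha(g_t)$. Since $W_nW_m=e^{i\pi\alpha n\wedge m}W_{n+m}$, a scalar symbol evolves by $U_t^*H_\alpha(f_0)U_t=H_\alpha(f_t)$, where
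$$
\partial_t\hat f_t(m)=-\sum_n\frac{\sin(\pi\alpha\,n\wedge m)}{\pi\alpha}\,\hat g_t(n)\,\hat f_t(m-n).\tag{5.1}
$$
At $\alpha=0$ this is transport along a Hamiltonian flow. Choose $g_t$ so that in this case $f_1=f_0\circ\Phi$.

The generator in (5.1) is skew-adjoint on $\ell^2(\mathbb Z^2)$. With $\langle m\rangle=1+|m|$ and $s\ge1$,
$$
\big|\langle m\rangle^s-\langle m-n\rangle^s\big|\,|n\wedge m|\le C_s\langle n\rangle^{s+1}\langle m-n\rangle^s .
$$
Gronwall's inequality gives $\|f_t\|_{H^s}\le C_s\|f_0\|_{H^s}$ for $0\le t\le1$, uniformly in $\alpha$. The generators at $\alpha$ and at $0$ differ by $O(\alpha^2)$ as maps $H^3\to L^2$. Hence $f_1\to f_0\circ\Phi$ in $L^2$, and then in $C^\infty$.

Apply this to each exponential $e^{2\pi im\cdot k}$, and sum with the Fourier coefficients of $a^{(\alpha)}$. This defines $\tilde a^{(\alpha)}$. The density of states is preserved, because $U_1$ belongs to the $C^*$-algebra generated by the $W_m$, on which the $(0,0)$ entry is a trace. $\square$

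### 5.2. Closed orbits

Let $\operatorname{Op}$ denote Weyl quantization on $L^2(\mathbb R_\theta;\mathfrak h)$, with $\kappa$ represented by $\frac\alpha{2\pi i}\partial_\theta$. For a periodic symbol, $\operatorname{Op}(a)=\int^\oplus_{[0,|\alpha|)}H_{\alpha,\theta}\,d\theta$. So it has the same spectrum and the same spectral null sets as $H_\alpha(a)$. We use the standard calculus of operator-valued symbols that are bounded with all derivatives [Z, Chapter 4], [Te, Appendix A].

**Lemma 5.2.** *Every closed energy $E_0>0$ has a neighborhood $I$ such that $\Sigma_\alpha\cap I$ is covered by $C/|\alpha|$ intervals of length $O(|\alpha|^\infty)$.*

*Proof.* Put $\mathsf H=\operatorname{Op}(a^{(\alpha)})$. Write the lift of $F_{E_0}$ as $\bigsqcup_n(F+n)$ with $F$ compact. Choose a real $\chi\in C_c^\infty(\mathbb R^2)$ that equals $1$ on an $\varepsilon$-neighborhood of $F$ and whose integer translates $\chi_n$ have disjoint supports. Choose a real $\tilde\chi\in C_c^\infty$ equal to $1$ near $\operatorname{supp}\chi$.

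Let $U$ be the $\varepsilon$-neighborhood of the lifted Fermi set. For $E$ near $E_0$ and small $\alpha$, the symbol $a^{(\alpha)}-E$ is uniformly invertible outside the $\varepsilon/2$-neighborhood. The parametrix construction gives
$$
\|\operatorname{Op}(r)\psi\|\le C\|(\mathsf H-E)\psi\|+O(|\alpha|^\infty)\|\psi\|
$$
for every bounded family of symbols $r$ that is $O(|\alpha|^\infty)$ on $U$ with all derivatives.

The $\ell^2(\mathbb Z^2)$-valued symbol $(\chi_n)_n$ is locally a constant unit vector on $U$. If $X$ is its quantization, the estimate applies to $(1\otimes\mathsf H)X-X\mathsf H$ and to $1-X^*X$. Also, $\operatorname{diag}(1-\operatorname{Op}\tilde\chi_n)X=O(|\alpha|^\infty)$.

For $E\in\Sigma_\alpha\cap I$, take a sufficiently accurate unit approximate eigenvector $\psi$. The vectors $\psi_n=\operatorname{Op}(\chi_n)\psi$ satisfy
$$
\sum_n\|\psi_n\|^2\ge\tfrac12,\qquad\sum_n\Big(\|(\mathsf H-E)\psi_n\|^2+\|(1-\operatorname{Op}\tilde\chi_n)\psi_n\|^2\Big)=O(|\alpha|^\infty).
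$$
For some $n$, both errors are therefore $O(|\alpha|^\infty)\|\psi_n\|$ and $\psi_n\ne0$. Integer translations of phase space commute with $\mathsf H$, so we may take $n=0$.

It follows that $E$ is within $O(|\alpha|^\infty)$ of the spectrum of the self-adjoint operator $\operatorname{Op}(\tilde\chi)\,\mathsf H\operatorname{Op}(\tilde\chi)$, which does not depend on $E$. Expanding $a^{(\alpha)}$ in its Fourier series shows that the square of its Hilbert–Schmidt norm is at most $C/|\alpha|$. So it has at most $C/|\alpha|$ eigenvalues near $I$. $\square$

## 6. Proofs of main results

*Proof of Theorem 1.4.* (1) By compactness it suffices to treat a small interval $I$ around an open energy $E_0$. The two curves in the definition are disjoint, since $n(E_0,\cdot)$ differs on them. They cut $\mathbb T^2$ into two annuli. Choose circles $\{\theta=\theta_0\}$ and $\{\theta=\theta_1\}$ bounding annuli of the same areas. By Moser's argument [MS], a symplectic diffeomorphism $\Phi$ takes these circles to the two curves.

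Replace $a^{(\alpha)}$ by the symbol $\tilde a^{(\alpha)}$ of Lemma 5.1. For small $I$ and $\alpha$, the operators $H_{0,\theta_0}$ and $H_{0,\theta_1}$ built from this symbol have spectra at a fixed distance from $I$, and different numbers of bands above $I$. By Proposition 3.1 with $p/q=0/1$, every $E\in I$ is $|\alpha|^{-1/2}$-good. Corollary 4.3 gives
$$
|\{E\in I:\nu'_\alpha(E)<c\}|\le2|\alpha|^{b/2}.
$$
Here $b$ is arbitrarily large, and $c$ does not depend on it.

(2) This follows from Lemma 5.2 by compactness.

(3) Eigenvalues of $a(k)$ are smooth wherever they are simple. By Sard's theorem, for almost every $E\notin\mathcal X$ the set $F_E$ is a finite union of disjoint smooth circles, and $n(E,\cdot)$ jumps by one across each of them. If one circle is non-contractible, pushing it to its two sides shows that $E$ is open. If all are contractible, choosing one lift of each shows that $E$ is closed. The last claim follows from (1) and (2) by exhausting $\mathcal O$ and $\mathcal C$ by compact sets. $\square$

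*Proof of Corollary 1.5.* Here $\mathcal X=\varnothing$. An energy is open exactly when $a<E$ on one of the curves $\gamma$ and $a>E$ on another. Thus $\mathcal O=(c_-,c_+)$. $\square$

*Proof of Theorem 1.1.* Let $\alpha=p/q+\delta$, and write $x=qn+r$ with $0\le r<q$. Then $V(\theta+x\alpha)=V(\theta+q\delta n+r\alpha)$. So (1.1) is the fiber, at flux $q\delta$, of a $q\times q$ symbol: the Floquet matrix with diagonal entries $V(\theta+r\alpha)$. As $\delta\to0$, it converges in $C^\infty$ to the Floquet matrix of $H_{p/q,\theta}$, for which $\mathcal X=\mathcal X_{p/q}$.

It remains to decide when a regular level set of the $j$-th band function has a non-contractible component. This function is even in $\kappa$ and strictly monotone on $[0,\frac12]$, with extreme values $E_j^\pm(\theta)$. There are three cases.

- If $\max E_j^-<E<\min E_j^+$, the level set consists of two graphs over the $\theta$-circle.
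- If $\min E_j^+<E<\max E_j^-$, it separates two circles $\{\theta=\mathrm{const}\}$, and so has a non-contractible component.
- If $E\notin J_j$, it misses a circle $\{\kappa=\mathrm{const}\}$ and a circle $\{\theta=\mathrm{const}\}$, and so lies in a disc.

Theorem 1.4(3) completes the proof. Corollary 1.2 is the case $q=1$, where $E_1^\pm=V\pm2$. $\square$

*Proof of Theorem 1.7.* Write $B|\Omega|/2\pi=l+\alpha$, where $l=B_0|\Omega|/2\pi$. Let $T_n$, $n\in\mathbb Z^2$, be the magnetic translations by lattice vectors, multiplied by $(-1)^{ln_1n_2}$. They commute with $\mathcal L_B$. For a suitably oriented basis, $T_nT_m=e^{-i\pi\alpha n\wedge m}T_{n+m}$. In the decomposition $L^2(\mathbb R^2)=\bigoplus_nT_nL^2(\Omega)$, the operator $e^{-\mathcal L_B}$ is therefore of the form (1.2), with
$$
\mathfrak h=L^2(\Omega),\qquad \hat a^{(\alpha)}(m)=1_\Omega\,e^{-\mathcal L_B}\,T_m1_\Omega .
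$$

By the Feynman–Kac–Itô formula [S, Section 15], the kernel of $e^{-\mathcal L_B/2}$ is continuous in $B$ and has a Gaussian bound independent of $B$. Write $e^{-\mathcal L_B}$ as the square of this operator, and sum the products of Hilbert–Schmidt norms over intermediate cells. This shows that $\hat a^{(\alpha)}(m)$ is continuous in $\alpha$ in trace norm, and that its trace norm has uniform Gaussian decay in $m$.

At $\alpha=0$ the symbol is the Bloch fiber of $e^{-\mathcal L_{B_0}}$. Apply Theorem 1.4 and the change of variable $E\mapsto e^{-E}$. $\square$

*Proof of Theorem 1.8.* Let $P_0$ be the projection onto the $n$-th Landau level. Let $P$ be the Riesz projection of $\mathcal L_B$ for the circle of radius $B$ around $(2n+1)B$. Let $\tau_u$, $u\in\mathbb R^2$, be conjugation by the magnetic translation that takes $V$ to $V(\cdot+u)$. It fixes $P_0$. By the resolvent expansion, $\tau_u(P)-P_0$ is periodic in $u$ and is $O(1/B)$ with all its $u$-derivatives.

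Put $Z=(1-(P-P_0)^2)^{-1/2}$. The Sz.-Nagy unitary $ZPP_0:\operatorname{Ran}P_0\to\operatorname{Ran}P$ turns the restriction of $\mathcal L_B-(2n+1)B$ into
$$
K=ZP_0VPP_0Z=P_0VP_0+O(1/B).
$$
All derivatives of $\tau_u(K)$ are bounded uniformly in $B$.

The guiding center $X=(X_1,X_2)$ generates the magnetic translations and acts irreducibly on $\operatorname{Ran}P_0$, with $[X_1,X_2]=\pm i/B$. By Schur's lemma, the $m$-th Fourier coefficient of $u\mapsto\tau_u(K)$ is $\hat a(m)e^{2\pi im\cdot X}$ with $\hat a(m)$ scalar. Hence $K=\operatorname{Op}(a^{(\alpha)})$, where $|\alpha|=2\pi/B$ and the symbols are bounded in $C^\infty$.

For each $m$ we have $P_0e^{2\pi im\cdot x}P_0=(1+O(1/B))\,e^{2\pi im\cdot X}P_0$, so $a^{(\alpha)}\to V$. Now apply Theorem 1.4, with $\mathcal O=(c_-(V),c_+(V))$. $\square$

## 7. Concluding remarks

We end with two matters that the theorems above do not settle.

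### 7.1. Band crossings

If bands meet only at isolated points, $\mathcal X$ has measure zero and Theorem 1.4 identifies the limit completely. If they cross along curves, there can be intervals of energies that are neither open nor closed, as in Remark 1.6. Magnetic breakdown between crossing orbits should then matter.

**Question 7.1.** Does $\operatorname{Leb}|_{\Sigma_\alpha}$ have a weak limit on such intervals, and is that limit always the restriction of Lebesgue measure to a set?

### 7.2. The rate of convergence

The errors in Theorem 1.4 are $O(|\alpha|^\infty)$ on compact subsets of $\mathcal O\cup\mathcal C$. We have no estimate near the energies of separatrices, and hence no rate in Corollary 1.5. Nor do we address whether the $C^\infty$ dependence on the frequency found in [GK] holds for other potentials. For the Almost Mathieu operator at irrational flux, the contributions of the separatrices to the total measure cancel exactly.

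**Question 7.2.** For a generic scalar symbol, does $|\Sigma_\alpha|$ have a full asymptotic expansion in powers of $\alpha$ as $\alpha\to0$ through irrational values?
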